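\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Prob}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\inc}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\title{A square root gap for discrete subgroups of $\SL_3(\bbR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lattice in $\SL_3(\bbR)$ has about $T^6$ elements of norm at most $T$.
We prove that every other Zariski dense discrete subgroup has at most $T^{3+o(1)}$ such elements.
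The bound given by property (T) is $T^{9/2+o(1)}$.
It follows that lattices are the only discrete subgroups carrying a finitely supported Zariski dense random walk
whose Poisson boundary is larger than the projective plane.
\end{abstract}

\noindent\textbf{Classification.} Primary 22E40; Secondary 37A, 60B15.

\noindent\textbf{Keywords.} Thin groups, growth indicator, stationary measures, incidences, Poisson boundary.

\section{Introduction}

In a simple Lie group of higher rank, a discrete subgroup that grows almost as fast as a lattice is a lattice.
This is a consequence of property (T), which does not distinguish Zariski dense subgroups from the others.
For Zariski dense subgroups it is natural to ask whether the threshold drops to \emph{half} of the exponent of a lattice,
the growth rate allowed by temperedness of $L^2(\Gamma\backslash G)$.
We show that it does for norm balls in $\SL_3(\bbR)$:
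if $\Gamma$ is discrete, Zariski dense, and not a lattice, then
\[
 \#\{\gamma\in\Gamma : \|\gamma\|\le T\}\le T^{3+o(1)}\qquad (T\to\infty).
\]
This is Theorem~\ref{T:main}. It applies, for example, to every Zariski dense subgroup of infinite index in $\SL_3(\bbZ)$.
No assumption is made on finite generation or on the limit set.

The proof uses the limit flags of a two-sided random walk on $\Gamma$.
If the exponent exceeds $3$, one can choose a walk of nearly maximal entropy
for which the limit point of the future and the limit line of the past both have two-dimensional laws (Section~\ref{S:measures}).
After a translation, this point and this line are nearly incident about as often as for Lebesgue measure (Section~\ref{S:incidences}).
Near incidences cause cancellation in the product of the past with the future,
and this produces more elements of small norm than $\Gamma$ contains (Section~\ref{S:gap}).

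\subsection*{Notations}

Throughout, $G=\SL_3(\bbR)$, $\Gamma<G$ is discrete and Zariski dense, $\|\cdot\|$ is the operator norm, and
\[
 \delta=\delta(\Gamma)=\limsup_{T\to\infty}\frac{\log\#\{\gamma\in\Gamma:\|\gamma\|\le T\}}{\log T}.
\]
The singular values of $g\in G$ are $s_1\ge s_2\ge s_3$. The vector $\kappa(g)=(\log s_i)$ lies in
$\fa^+=\{t_1\ge t_2\ge t_3,\ \sum t_i=0\}$. We put
\[
 \alpha_1=t_1-t_2,\qquad \alpha_2=t_2-t_3,\qquad \rho=\alpha_1+\alpha_2,\qquad
 \iota(t_1,t_2,t_3)=(-t_3,-t_2,-t_1).
\]
Note that $3t_1=2\alpha_1+\alpha_2$.

Let $\bbP$ be the real projective plane and $\bbP^*$ the space of its lines.
A point is represented by a unit vector and a line by a unit normal.
This identifies $\bbP^*$ with $\bbP$, with $g$ acting on lines by $(g^{\mathsf T})^{-1}$.
Both spaces carry the metric $d(x,y)=|x\wedge y|$, and $\inc{\ell}{p}=|\ell\cdot p|$ is the distance from the point $p$ to the line $\ell$.
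If distinct lines $\ell,m$ meet at $z$, then
\begin{equation}\label{e:sine}
 \inc{\ell}{p}=d(p,z)\,d(\ell,m)\qquad (p\in m).
\end{equation}

Fix a singular value decomposition $g=\sum s_i\,a_ib_i^{\mathsf T}$ for each $g$.
The \emph{attracting flag} of $g$ consists of the point $p^+(g)=a_1$ and the line $\ell^+(g)$ with normal $a_3$.
The \emph{repelling flag} consists of $p^-(g)=b_3$ and the line $\ell^-(g)$ with normal $b_1$.
Inversion exchanges the two flags. For matrices $Y$ of suitable size,
\begin{equation}\label{e:svd}
 \|gY\|\ge\|g\|\,|Y^{\mathsf T}\ell^-(g)|,\qquad \|Yg\|\ge\|g\|\,|Yp^+(g)|.
\end{equation}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.
In arguments with a small parameter $\eta>0$ and a time $n\to\infty$, we write $A\lessapprox B$
if $A\le e^{C\eta n}B$ for all large $n$, with $C$ independent of $\eta$ and $n$.

\section{Stationary measures}\label{S:measures}

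This section provides random walks on $\Gamma$ with large entropy,
and shows that their stationary measures on $\bbP$ have full dimension.

\subsection*{Random walks}

By a \emph{step distribution} on $\Gamma$ we mean a finitely supported probability measure $\mu$
whose support generates a Zariski dense subgroup.
Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$, and let $x_n=\gamma_1\cdots\gamma_n$.
The Lyapunov exponents satisfy $\lambda_1>\lambda_2>\lambda_3$ (Guivarc'h--Raugi \cite{GR}, Gol'dsheid--Margulis \cite{GM}). Put
\[
 \chi_1=\lambda_1-\lambda_2,\qquad \chi_2=\lambda_1-\lambda_3,\qquad\text{so that}\qquad \chi_1+\chi_2=3\lambda_1 .
\]
Let $h=\lim H(\mu^{*n})/n$ be the entropy of the walk.
Almost surely there is a limit flag $(p,\ell)$, and
\begin{equation}\label{e:typical}
\begin{aligned}
 \kappa(x_n)&=n(\lambda_1,\lambda_2,\lambda_3)+o(n), &\qquad \mu^{*n}(x_n)&=e^{-nh+o(n)},\\
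 d(p^+(x_n),p)&\le e^{-n\chi_1+o(n)}, & d(\ell^+(x_n),\ell)&\le e^{-n(\lambda_2-\lambda_3)+o(n)}.
\end{aligned}
\end{equation}
These are the theorems of Oseledets and Shannon; see \cite{BQ,KV}.
The laws of $p$ and $\ell$ give no mass to projective lines in $\bbP$ and $\bbP^*$ \cite{BQ}.
By compactness they give uniformly small mass to thin neighborhoods of projective lines.

The law $\sigma$ of $p$ is $\mu$-stationary. Its Furstenberg entropy is
\[
 h_F=\sum_g\mu(g)\int\log\frac{dg\sigma}{d\sigma}\,dg\sigma .
\]
One has $h_F\le h$, with equality if and only if $(\bbP,\sigma)$ is the Poisson boundary \cite{KV,Kai}.
Since $\Gamma$ is discrete, the flag space with the law of $(p,\ell)$ is always the Poisson boundary (Ledrappier \cite{Led}).
Thus $h_F=h$ if and only if $\ell$ is a measurable function of $p$.

\begin{theorem}[Rapaport \cite{Rap}, Ledrappier--Lessa \cite{LL}, Li--Pan--Xu \cite{LPX}]\label{T:LPX}
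There is a number $D$ with $\sigma(B(x,t))=t^{D+o(1)}$ as $t\to0$, for $\sigma$-a.e.\ $x$.
One has $h_F\ge\min(h,\chi_1)$. If $h_F\ge\chi_1$, then
\[
 h_F=\chi_1+(D-1)\chi_2 .
\]
\end{theorem}

These statements are collected in \cite[\S1.2]{LPX}, whose separation hypothesis follows from discreteness.
The inequality holds because typical radial projections of $\sigma$ have dimension equal to $\min(1,h/\chi_1)$ and at most $h_F/\chi_1$.
Since $D\le2$, the theorem gives $h_F\le3\lambda_1$.

\subsection*{Full dimension}

The next statement is a projective counterpart of a result of Hochman and Rapaport on self-affine measures \cite{HR}.
We derive it from Theorem~\ref{T:LPX} by C\'ordoba's argument \cite{Cor}.

\begin{theorem}\label{T:dim}
If $h_F<h$, then $D=2$ and $h_F=3\lambda_1$. In particular, $D=2$ whenever $h>3\lambda_1$.
\end{theorem}

\begin{proof}
Assume $h_F<h$, and put $r=e^{-n\chi_1}$ and $w=e^{-n\chi_2}$.
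Theorem~\ref{T:LPX} gives $h_F\ge\chi_1$ and
\[
 e^{-nh_F}=(r/w)\,w^D .
\]
Fix a small $\eta>0$. To a flag $(p,\ell)$ associate the tube
\[
 T(p,\ell)=\{x\in\bbP : d(x,p)\le e^{\eta n}r,\ \ \inc{\ell}{x}\le e^{\eta n}w\}.
\]
Call a tube $T$ \emph{rich in} a set $E$ if $\sigma(E\cap T)\ge e^{-n(h_F+\eta)}$.

\begin{lemma}\label{L:rich}
Let $(p,\ell)$ be the limit flag and let $E_n\subset\bbP$ be any measurable sets.
The probability that $p\in E_n$ and $T(p,\ell)$ is not rich in $E_n$ tends to $0$.
\end{lemma}

\begin{proof}
Write $(p,\ell)=x_n(p',\ell')$, where $(p',\ell')$ is independent of $x_n$ and has the same law as $(p,\ell)$.
Let $z$ be another independent point with law $\sigma$. We have
\[
 d(x_nz,p)\le\frac{s_1(x_n)s_2(x_n)}{|x_nz|\,|x_np'|},\qquad
 \inc{\ell}{x_nz}\le\frac1{|x_nz|\,|(x_n^{\mathsf T})^{-1}\ell'|}.
\]
By \eqref{e:svd}, \eqref{e:typical} and the smallness of neighborhoods of lines, $x_nz\in T(p,\ell)$ with probability tending to $1$.

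Let $f_n=dx_n\sigma/d\sigma$. By the chain rule $\log f_n(p)$ is a Birkhoff sum with mean $nh_F$.
As $(x_n,x_nz)$ and $(x_n,p)$ have the same law, $f_n(x_nz)\le e^{n(h_F+\eta/2)}$ with probability tending to $1$.
So the random set
\[
 U_n=T(p,\ell)\cap\{f_n\le e^{n(h_F+\eta/2)}\}
\]
satisfies $x_n\sigma(U_n)\to1$ in probability.

Fix $c>0$. Since $x_n\sigma(E_n)=\Prob(p\in E_n\mid x_n)$, the event that $p\in E_n$ and $x_n\sigma(E_n)\le c$ has probability at most $c$.
Outside an event of probability $c+o(1)$, the condition $p\in E_n$ therefore implies
\[
 \sigma(E_n\cap T(p,\ell))\ge e^{-n(h_F+\eta/2)}\,x_n\sigma(E_n\cap U_n)\ge \tfrac c2\, e^{-n(h_F+\eta/2)} .
\]
As $c$ is arbitrary, the lemma follows.
\end{proof}

Because $h_F<h$, the line $\ell$ is not a function of $p$.
So there is $\theta>0$ such that two lines chosen conditionally independently given $p$
are at distance at least $2\theta$ with positive probability.
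By Egorov's theorem this remains true when we also require $p\in E$,
for some set $E$ on which $\sigma(B(x,t))=t^{D+o(1)}$ uniformly.

Let $E_n$ be the set of $x\in E$ lying on two lines at distance at least $2\theta$ whose tubes at $x$ are both rich in $E$.
By Lemma~\ref{L:rich}, $\liminf\sigma(E_n)>0$.
By the same lemma, for large $n$ some tube $T(p_0,\ell_0)$ is rich in $E_n$.
Take a maximal $e^{2\eta n}w$-separated subset $p_1,\dots,p_N$ of $E_n\cap T(p_0,\ell_0)$.
The balls of this radius about the $p_i$ have measure $\lessapprox w^D$, so $N\gtrapprox r/w$.
For each $i$ choose $\ell_i\ni p_i$ with $d(\ell_i,\ell_0)\ge\theta$ and $T(p_i,\ell_i)$ rich in $E$.

Partition $\bbP$ into cells comparable to discs of radius $w$, and let $Q_i$ be the set of cells meeting $E\cap T(p_i,\ell_i)$.
Richness and the shape of the tube give
\[
 r/w\lessapprox |Q_i|\lessapprox r/w .
\]
Let $i\ne j$. The points $p_i,p_j$ are within $e^{\eta n}w$ of $\ell_0$, which is transverse to $\ell_i$,
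so $\inc{\ell_i}{p_j}\gtrsim d(p_i,p_j)$.
If $Q_i\cap Q_j\ne\emptyset$, then $\ell_j$ comes within $O(e^{\eta n}w)$ of $\ell_i$ at distance $O(e^{\eta n}r)$ from $p_j$.
By \eqref{e:sine} this forces $d(\ell_i,\ell_j)\gtrapprox d(p_i,p_j)/r$. Hence in all cases
\[
 |Q_i\cap Q_j|\lessapprox r/d(p_i,p_j).
\]
The $p_j$ are separated along $\ell_0$, so summing a harmonic series gives $\sum_j|Q_i\cap Q_j|\lessapprox r/w$.
By the Cauchy--Schwarz inequality,
\[
 \Big|\bigcup_iQ_i\Big|\ge\frac{(\sum_i|Q_i|)^2}{\sum_{i,j}|Q_i\cap Q_j|}\gtrapprox N\,\frac rw\gtrapprox\Big(\frac rw\Big)^2 .
\]
All these cells meet $E$ and lie within $O(e^{\eta n}r)$ of $p_1\in E$. Comparing measures of balls, there are $\lessapprox(r/w)^D$ of them.
Since $r/w=e^{n(\lambda_2-\lambda_3)}$ and $\eta$ is arbitrary, $D=2$. Then $h_F=\chi_1+\chi_2=3\lambda_1$.
\end{proof}

\subsection*{Walks of large entropy}

Quint's \emph{growth indicator} is the function on $\fa^+\setminus\{0\}$ given by $\psi(v)=|v|\inf_{\mathcal C}\tau_{\mathcal C}$.
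Here $\mathcal C$ runs over the open cones containing $v$, and $\tau_{\mathcal C}$ is the abscissa of convergence of
$\sum_{\gamma\in\Gamma,\,\kappa(\gamma)\in\mathcal C}e^{-s|\kappa(\gamma)|}$.
It is homogeneous and $\iota$-invariant.
Quint \cite{Q1} proved that it is concave and upper semicontinuous, and that
\begin{equation}\label{e:quint}
 \limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:\phi(\kappa(\gamma))\le R\}=\max_{v}\frac{\psi(v)}{\phi(v)}
\end{equation}
for every linear form $\phi$ that is positive on $\fa^+\setminus\{0\}$. In particular $\delta=\max\psi/t_1$.

The following is a standard use of Schottky semigroups; compare the variational principle in \cite{JLPX}.

\begin{proposition}\label{P:walks}
Let $v$ be in the interior of $\fa^+$ with $\psi(v)>0$, and let $\epsilon>0$.
There are $R>0$ and a step distribution on $\Gamma$ with
\[
 h\ge(\psi(v)-\epsilon)R,\qquad \lambda_1\le(t_1(v)+\epsilon)R,\qquad -\lambda_3\le(-t_3(v)+\epsilon)R .
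\]
\end{proposition}

\begin{proof}
We may take $\epsilon$ small. By the definition of $\psi$ and the pigeonhole principle, along a sequence $R\to\infty$
there are sets $S\subset\Gamma$ with $|S|\ge e^{(\psi(v)-\epsilon/2)R}$
such that $\kappa(S)$ has diameter at most $1$ and lies within $\epsilon R/2$ of $Rv$.
At a cost polynomial in $R$, and after passing to a subsequence,
we may assume that the attracting and repelling flags of the elements of $S$ converge uniformly to flags $\xi^+$ and $\xi^-$.

The set of $\gamma\in\Gamma$ with $\gamma\xi^+$ transverse to $\xi^-$ is Zariski dense.
Every Zariski dense subgroup of $G$ has a finitely generated Zariski dense subgroup \cite{Tits},
so this set contains a finite $F$ such that $FF^{-1}$ generates a Zariski dense group.
Let $B$ be a compact neighborhood of $F\xi^+$ consisting of flags transverse to $\xi^-$.
For large $R$ we have $\gamma sB\subset B$ for all $\gamma\in F$ and $s\in S$.

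Suppose that $s\xi=\tilde s\tilde\xi$ with $s,\tilde s\in S$ and $\xi,\tilde\xi\in B$.
Write $s=kak'$ in the Cartan decomposition.
Then $k'\xi$ is the image of the standard flag under a bounded lower unipotent matrix $u$. Use the same notation for $\tilde s$.
The matrix
\[
 b=(\tilde k\,\tilde a\tilde u\tilde a^{-1})^{-1}(k\,aua^{-1})
\]
is bounded and upper triangular. Therefore
$\tilde s^{-1}s=\tilde k'^{-1}\tilde u\,(\tilde a^{-1}ba)\,u^{-1}k'$ is bounded independently of $R$.
By discreteness we may replace $S$ by a fixed proportion of it and assume that the sets $sB$ are disjoint.

Let $\mu$ be the law of $\gamma s$, with $(\gamma,s)$ uniform in $F\times S$.
The group generated by its support contains $FF^{-1}$.
Given $\gamma_1,\dots,\gamma_n\in F$, the product $\gamma_1s_1\cdots\gamma_ns_n$ determines all the factors $s_i\in S$, by ping-pong.
So $h\ge\log|S|$. The bounds on $\lambda_1$ and $-\lambda_3$ follow for large $R$ from submultiplicativity of $\|g\|$ and $\|g^{-1}\|$.
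\end{proof}

\section{Incidences}\label{S:incidences}

Two-dimensional sets of points and of lines need not have any incidences: take a disc and the lines that miss it.
We now show that when $\delta>3$, some element of $\Gamma$ moves one set into incidence with the other.

\subsection*{The incidence form}

\begin{definition}
A finite measure $M$ on $\bbP$ or $\bbP^*$ is \emph{regular} if for every $\epsilon>0$ there is $C_\epsilon$ with
$M(B(x,r))\le C_\epsilon r^{2-\epsilon}$ for all $x$ and all $r\le1$.
Measures $M$ on $\bbP$ and $M^*$ on $\bbP^*$ \emph{meet} if
\[
 \liminf_{r\to0}\ \frac1r\,(M\times M^*)\{(p,\ell):\inc{\ell}{p}\le r\}>0 .
\]
\end{definition}

Regularity passes to restrictions, finite sums and $G$-translates.
For fixed $g$ we have $\inc{g\ell}{gp}\asymp\inc{\ell}{p}$, so $gM$ and $gM^*$ meet if and only if $M$ and $M^*$ do.
Covering by discs shows that a regular measure gives mass
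\begin{equation}\label{e:rect}
 O_\epsilon(t\,r^{1-\epsilon})
\end{equation}
to the $r$-neighborhood of a segment of length $t\ge r$.

We use the high-low method, which goes back to Roth \cite{Roth}; see Guth--Solomon--Wang \cite{GSW}.
The inequality below is a spherical form of the one of Cohen--Pohoata--Zakharov \cite{CPZ}.

Let $H_t$ be the heat semigroup on $\bbP$, and let $\mathcal R$ be the operator that averages a function over each line.
For $0<r\le1$ put
\[
 I_r(M,M^*)=(\mathcal RH_{r^2}M,\,H_{r^2}M^*)_{L^2}=\iint K_r(\inc{\ell}{p})\,dM(p)\,dM^*(\ell).
\]
The kernel $K_r$ is the average of a heat kernel over a line. The Gaussian bounds give
\begin{equation}\label{e:kernel}
 r^{-1}\mathbf 1_{\{t\le r\}}\lesssim K_r(t)\lesssim r^{-1}e^{-ct^2/r^2}.
\end{equation}
Put also
\[
 \mathcal E_r(M)=r^{-2}\int M(B(x,r))\,dM(x).
\]
For a partition into cells $Q$ comparable to discs of radius $r$, one has $\mathcal E_r(M)\asymp r^{-2}\sum M(Q)^2$.
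The Cauchy--Schwarz inequality then gives, for fixed $A\ge1$,
\begin{equation}\label{e:energy}
 \mathcal E_r(M)\gtrsim M(\bbP)^2,\qquad \mathcal E_{Ar}(M)\lesssim_A\mathcal E_r(M),\qquad \|H_{r^2/4}M\|_2^2\lesssim\mathcal E_r(M).
\end{equation}

\begin{lemma}\label{L:highlow}
For $r/2\le r'\le r\le1$,
\[
 |I_r(M,M^*)-I_{r'}(M,M^*)|\lesssim\big(r\,\mathcal E_r(M)\,\mathcal E_r(M^*)\big)^{1/2}.
\]
If $M$ and $M^*$ are regular, then $I(M,M^*)=\lim_{r\to0}I_r(M,M^*)$ exists, and it is positive if and only if $M$ and $M^*$ meet.
\end{lemma}

\begin{proof}
On spherical harmonics of degree $j$, the operator $\mathcal R$ is multiplication by the Legendre value $P_j(0)=O((1+j)^{-1/2})$.
Put $x=r^2j(j+1)$ and $x'=r'^2j(j+1)$. The multiplier of $I_r-I_{r'}$ satisfies
\[
 |P_j(0)|\,|e^{-2x}-e^{-2x'}|\lesssim(1+j)^{-1/2}x^{1/4}e^{-x/2}\le r^{1/2}e^{-x/2}.
\]
The inequality now follows from \eqref{e:energy}.
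For regular measures $\mathcal E_r\lesssim_\epsilon r^{-\epsilon}$, so the limit exists.

Let $\varphi(r)=(M\times M^*)\{\inc{\ell}{p}\le r\}$. By \eqref{e:kernel}, $\varphi(r)\lesssim rI_r$.
So measures that meet have $I>0$, and in any case $\varphi(r)\lesssim r$.
The upper bound in \eqref{e:kernel} then gives
\[
 I_r\lesssim r^{-1}\varphi(2^Jr)+\sum_{k\ge J}2^ke^{-c4^k}.
\]
Taking $J$ large proves the converse.
\end{proof}

\subsection*{Translates that meet}

An element $\gamma$ maps most of $\bbP$ into a tube of area about $\|\gamma\|^{-3}$.
When $\delta>3$ these tubes overlap heavily, and this is the source of incidences.

\begin{theorem}\label{T:meet}
Assume $\delta>3$. For any non-zero regular measures $M$ on $\bbP$ and $M^*$ on $\bbP^*$,
there is $\gamma\in\Gamma$ such that $\gamma M$ and $M^*$ meet.
\end{theorem}

\begin{proof}
We first find a large family of elements whose tubes have length comparable to $1$.

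\begin{lemma}\label{L:family}
There is $\zeta>0$ such that, for arbitrarily small $w$, some coset $g\Gamma$ contains a finite set $\Omega$
of cardinality $N\gtrsim w^{-1-\zeta}$ with the following properties.
\begin{itemize}
 \item[{\rm(i)}] Each $\omega\in\Omega$ has $s_1\asymp s_2\asymp w^{-1/3}$ and $s_3\asymp w^{2/3}$.
 \item[{\rm(ii)}] A ball of radius $w$ in $\bbP^*$ contains $\ell^+(\omega)$ for $O(1)$ elements $\omega\in\Omega$.
\end{itemize}
The implied constants do not depend on $w$.
\end{lemma}

\begin{proof}
Choose $\zeta>0$ with $3+3\zeta<\delta$.
There are arbitrarily large $t=(t_1,t_2,t_3)\in\fa^+$ such that at least $e^{(3+3\zeta)t_1}$ elements $\gamma\in\Gamma$ have $|\kappa(\gamma)-t|\le1$.
Put $a=\alpha_1(t)$, $b=\alpha_2(t)$ and $w=e^{-b}$.
Cover $\bbP$ by $O(e^{2a})$ balls of radius $e^{-a}$.
One of them, centered at $ke_1$ with $k\in\operatorname{SO}(3)$, contains $p^+(\gamma)$ for
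\[
 N\gtrsim e^{(3+3\zeta)t_1-2a}=e^{b+\zeta(2a+b)}\ge w^{-1-\zeta}
\]
of these elements. Let $\Omega$ consist of the corresponding products $\omega=g\gamma$, where
\[
 g=\diag(e^{-2a/3},e^{a/3},e^{a/3})\,k^{-1}.
\]
Since $|gp^+(\gamma)|\lesssim e^{-2a/3}$, we have
\[
 \|\omega\|\lesssim e^{t_1-2a/3}+e^{t_2+a/3}=2e^{b/3},\qquad
 \|\omega^{-1}\|\ge\|\gamma^{-1}\|/\|g\|\gtrsim e^{2b/3}.
\]
As $\|\omega^{-1}\|=s_1(\omega)s_2(\omega)$, this proves (i).

If $d(\ell^+(\omega),\ell^+(\omega'))\le2w$, then $|\omega'^{\mathsf T}\ell^+(\omega)|\lesssim w^{2/3}$, and so
\[
 \|\omega^{-1}\omega'\|\lesssim w^{-2/3}\,|\omega'^{\mathsf T}\ell^+(\omega)|+w^{1/3}\|\omega'\|\lesssim1 .
\]
Since $\omega^{-1}\omega'\in\Gamma$, discreteness gives (ii).
Finally (ii) gives $N\lesssim w^{-2}$, while $N\to\infty$ as $t\to\infty$. Hence $w\to0$.
\end{proof}

Normalize $M$ and $M^*$ to be probability measures, and fix $0<\epsilon<\min(\zeta/3,1/2)$.
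From now on, constants may depend on $\Gamma,M,M^*,\epsilon$, but not on $w$.
For a small fixed $c_0>0$ and each $\omega\in\Omega$, the restrictions
\[
 M_\omega=M|_{\{x\,:\,d(x,p^-(\omega))\ge c_0\}},\qquad M^*_\omega=M^*|_{\{\ell\,:\,\inc{\ell}{p^-(\omega)}\ge c_0\}}
\]
have mass at least $1/2$.

By (i), $\omega$ acts projectively as $\diag(1,1,w)$, up to rotations and a bounded diagonal matrix.
Away from $e_3$, this map preserves the coordinate $[x_1:x_2]$ and multiplies the coordinate $x_3/|(x_1,x_2)|$ by $w$.
So the preimage of an $r$-ball in this region is covered by $O(1/w)$ balls of radius $r$.
On the lines that avoid $e_3$, the map is a homothety of ratio $w$ in the affine chart.
Thus, for some constant $A\ge1$:
\begin{itemize}
 \item $\omega M_\omega$ is carried by $\{x:\inc{\ell^+(\omega)}{x}\le Aw\}$, and gives mass $\lesssim r^{2-\epsilon}/w$ to $r$-balls;
 \item $\omega M^*_\omega$ is carried by $B(\ell^+(\omega),Aw)$, and gives mass $\lesssim(r/w)^{2-\epsilon}$ to $r$-balls.
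\end{itemize}
Define
\[
 \overline M=\frac1N\sum_{\omega}\omega M_\omega,\qquad \overline M{}^*=\frac1N\sum_\omega\omega M^*_\omega,
\]
and measure the overlap of the tubes by
\[
 V=\frac1{Nw}\int\#\{\omega\in\Omega:\inc{\ell^+(\omega)}{x}\le2Aw\}\,d\overline M(x).
\]
For $r\le w$, the two properties above and (ii) give
\begin{equation}\label{e:EE}
 \mathcal E_r(\overline M)\lesssim r^{-\epsilon}V,\qquad \mathcal E_r(\overline M{}^*)\lesssim\frac{r^{-\epsilon}}{Nw^2}.
\end{equation}
By \eqref{e:energy}, these bounds persist for $r\le3Aw$, and the first one with $r=w$ gives $V\gtrsim w^\epsilon$.

If $\inc{\ell^+(\omega)}{x}\le2Aw$, then $\inc{\ell}{x}\le3Aw$ for $\omega M^*_\omega$-almost every $\ell$.
Hence \eqref{e:kernel} gives $I_{3Aw}(\overline M,\overline M{}^*)\gtrsim V$.
Summing Lemma~\ref{L:highlow} over the dyadic scales below $3Aw$, and using \eqref{e:EE}, we obtain
\[
 I(\overline M,\overline M{}^*)\ge cV-Cw^{1/2-\epsilon}\Big(\frac V{Nw^2}\Big)^{1/2}
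 \ge V^{1/2}\big(c'w^{\epsilon/2}-C'w^{\zeta/2-\epsilon}\big).
\]
This is positive for small $w$, because $3\epsilon<\zeta$.
Since $I$ is additive in each variable, $I(\omega M_\omega,\omega'M^*_{\omega'})>0$ for some $\omega,\omega'\in\Omega$.
So $\omega M$ and $\omega'M^*$ meet, and we take $\gamma=\omega'^{-1}\omega\in\Gamma$.
\end{proof}

\section{The growth gap}\label{S:gap}

A lattice in $G$ has $\psi=2\rho$ and $\delta=6$; see \cite{DRS,EM} for precise counts.
Gaps below the growth of a lattice were deduced from property (T) by Leuzinger \cite{Leu} and Quint \cite{Q2}.
The best general bound we know of is that of Lee and Oh \cite[Theorem 7.1]{LO}, based on Oh's estimates for matrix coefficients \cite{Oh}.
For $\SL_3(\bbR)$ it says that a discrete subgroup of infinite covolume satisfies
\begin{equation}\label{e:T}
 \psi\le\tfrac32\rho=\rho+\tfrac12(\alpha_1+\alpha_2),
\end{equation}
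which gives $\delta\le9/2$.

The stronger inequality $\psi\le\rho$ is equivalent to temperedness of $L^2(\Gamma\backslash G)$ \cite{LWW}, and it would give $\delta\le3$.
It is known for some classes, such as Hitchin groups \cite{KMO}.
It is not a general consequence of higher rank and Zariski density, since Fr\k{a}czyk and Oh \cite{FO} found counterexamples in $\operatorname{SO}(n,2)$.
Nor can one rely on the limit set being small, since it may be the whole flag space \cite{DH}.

\begin{theorem}\label{T:main}
Let $\Gamma<\SL_3(\bbR)$ be discrete and Zariski dense. If $\Gamma$ is not a lattice, then $\delta(\Gamma)\le3$.
Equivalently,
\[
 \psi\le\rho+\min(\alpha_1,\alpha_2).
\]
In particular $\psi\le\rho$ on both walls of $\fa^+$.
\end{theorem}

The two forms are equivalent because $\delta=\max\psi/t_1$, $3t_1=\rho+\alpha_1$, and $\psi\circ\iota=\psi$.

\begin{remarks}
\begin{itemize}
 \item[(1)] Zariski density is needed: the subgroup $\SL_2(\bbZ)\ltimes\bbZ^2$ has $\delta=4$.
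 \item[(2)] The theorem improves \eqref{e:T} in every direction except $\alpha_1=\alpha_2$.
 We do not claim that $\psi\le\rho$ in the interior of $\fa^+$, and we do not know whether the constant $3$ is optimal.
\end{itemize}
\end{remarks}

\subsection*{Multiplying the past by the future}

\begin{proposition}\label{P:count}
Assume that $\Gamma$ is not a lattice and that $\delta>3$. Then every step distribution on $\Gamma$ with $h>3\lambda_1$ satisfies
\[
 2h\le2\lambda_1+(\delta-1)(-\lambda_3).
\]
\end{proposition}

\begin{proof}
Take independent $\gamma_{\pm1},\gamma_{\pm2},\dots$ with law $\mu$.
The \emph{future} is the walk $\gamma_1\cdots\gamma_n$, and the \emph{past} is $y_n=\gamma_{-n}\cdots\gamma_{-1}$.
The transposes $y_n^{\mathsf T}$ form a random walk on $\Gamma^{\mathsf T}$ with the same entropy and exponents.
So the repelling flags of $y_n$ converge to a flag $(q,\ell)$, and the normal of $\ell$ is the limit point of $y_n^{\mathsf T}$.

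By Theorem~\ref{T:dim}, the limit point of the future and the line $\ell$ both have laws of exact dimension $2$.
Egorov's theorem gives events $\mathcal A_+$ and $\mathcal A_-$ of positive probability,
depending on the future and on the past respectively, on which \eqref{e:typical} and the local dimension estimate hold uniformly
for the corresponding walk.
The law $M$ of the limit point restricted to $\mathcal A_+$, and the law $M^*$ of $\ell$ restricted to $\mathcal A_-$, are then regular.

By Theorem~\ref{T:meet} there is $\gamma_0\in\Gamma$ such that $\gamma_0M$ and $M^*$ meet. From now on let
\[
 x_n=\gamma_0\gamma_1\cdots\gamma_n,
\]
and let $(p,m)$ be the limit of the attracting flags of $x_n$.
The fixed factor $\gamma_0$ changes neither the rates in \eqref{e:typical} nor the probabilities of individual values.

Fix $0<\beta<\chi_1$ and put $r=e^{-\beta n}$.
Fix $0<\eta<1/4$ so small that $(1+\eta)\beta<\chi_1$ and $\eta\beta<\lambda_2-\lambda_3$.
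Let $\mathcal G_n$ be the part of $\mathcal A_+\cap\mathcal A_-$ on which
\begin{equation}\label{e:good}
 r^{1+\eta}\le\inc{\ell}{p}\le r,\qquad d(p,q)\ge r^\eta,\qquad d(\ell,m)\ge r^\eta .
\end{equation}
Within $\mathcal A_+\cap\mathcal A_-$, the event $\inc{\ell}{p}\le r$ has probability $\gtrsim r$, since past and future are independent and the measures meet.
Each of the other three conditions removes probability $o(r)$ from it.
This follows from \eqref{e:rect}, conditioning on the past for the first two and on the future for the last. Therefore
\begin{equation}\label{e:Gn}
 \Prob(\mathcal G_n)\gtrsim r .
\end{equation}

On $\mathcal G_n$ write
\[
 \bar p=p^+(x_n),\qquad \bar m=\ell^+(x_n),\qquad \bar q=p^-(y_n),\qquad \bar\ell=\ell^-(y_n).
\]
By the choice of $\eta$, the distances $d(\bar p,p)$ and $d(\bar\ell,\ell)$ are $o(r^{1+\eta})$,
and $d(\bar q,q)$ and $d(\bar m,m)$ are $o(r^\eta)$.
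So \eqref{e:good} holds for the barred flags up to a factor $2$. In particular
\begin{equation}\label{e:norm}
 \|y_nx_n\|\lesssim s_1(y_n)s_1(x_n)\inc{\bar\ell}{\bar p}+s_1(y_n)s_2(x_n)+s_2(y_n)s_1(x_n)\lessapprox e^{n(2\lambda_1-\beta)} .
\end{equation}

It remains to show that these short products are mostly distinct.
Let $\mathcal P_n\subset\Gamma\times\Gamma$ be the set of values taken by $(y_n,x_n)$ on $\mathcal G_n$.
A pair with the same product as $(y_n,x_n)$ has the form $(y_nu,u^{-1}x_n)$ with $u\in\Gamma$.

\begin{lemma}\label{L:collision}
On $\mathcal G_n$, if $(y_nu,u^{-1}x_n)\in\mathcal P_n$, then
\[
 \|u^{-1}\|\lessapprox\|u\|\lessapprox r^{-1},\qquad d(p,p^+(u))\lessapprox\|u\|^{-1},\qquad d(\ell,\ell^+(u))\lessapprox\|u\|^{-1}.
\]
\end{lemma}

\begin{proof}
The elements $y_n$, $y_nu$, $x_n$ and $u^{-1}x_n$ have the same singular values up to factors $e^{o(n)}$.
Applying \eqref{e:svd} to $y_nu$, $x_n^{-1}u$, $u^{-1}x_n$ and $u^{-1}y_n^{-1}$ gives
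\begin{equation}\label{e:four}
 |u^{\mathsf T}\bar\ell|,\quad |u^{\mathsf T}\bar m|,\quad |u^{-1}\bar p|,\quad |u^{-1}\bar q|\quad\lessapprox\quad1 .
\end{equation}
Since $d(\bar\ell,\bar m)\gtrapprox1$ and $d(\bar p,\bar q)\gtrapprox1$, each of $u^{\mathsf T}$ and $u^{-1}$ has norm $\lessapprox1$ on some plane.
Thus $s_2(u)\lessapprox1$ and $s_2(u)^{-1}\lessapprox1$.
As $\|u^{-1}\|=\|u\|\,s_2(u)$, we get $\|u\|\lessapprox\|u^{-1}\|\lessapprox\|u\|$.

Let $z=\bar\ell\cap\bar m$, and let $L$ be the line through $\bar p$ and $\bar q$.
By \eqref{e:svd} and \eqref{e:four}, the point $p^+(u)$ is at distance $\lessapprox\|u\|^{-1}$ from both $\bar\ell$ and $\bar m$.
Likewise the line $\ell^+(u)$ is at distance $\lessapprox\|u\|^{-1}$ from both $\bar p$ and $\bar q$. Hence
\begin{equation}\label{e:zL}
 d(p^+(u),z)\lessapprox\|u\|^{-1},\qquad d(\ell^+(u),L)\lessapprox\|u\|^{-1}.
\end{equation}
By \eqref{e:sine} and \eqref{e:good},
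\[
 d(\bar p,z)\lesssim r^{1-\eta},\qquad r^{1+\eta}\lesssim d(\bar\ell,L)\lesssim r^{1-\eta}.
\]
In particular $d(z,\bar q)\gtrsim r^\eta$. The lines $L$ and $\bar\ell$ meet at $\bar q$, so \eqref{e:sine} also gives
\[
 \inc{L}{z}=d(z,\bar q)\,d(L,\bar\ell)\gtrsim r^{1+2\eta}.
\]
But $p^+(u)\in\ell^+(u)$, so \eqref{e:zL} gives $\inc{L}{z}\lessapprox\|u\|^{-1}$. Therefore $r\lessapprox\|u\|^{-1}$.
Since $d(p,z)\lessapprox r$ and $d(\ell,L)\lessapprox r$, the last two assertions follow from \eqref{e:zL}.
\end{proof}

For $u\in\Gamma$, let $\mathcal G_n(u)$ be the part of $\mathcal G_n$ on which $(y_nu,u^{-1}x_n)\in\mathcal P_n$.
On this event $\ell$ lies in a fixed ball of radius $\lessapprox\|u\|^{-1}$.
Given $\ell$, the point $p$ lies within $O(r)$ of a segment of length $\lessapprox\|u\|^{-1}$.
By regularity and \eqref{e:rect},
\[
 \Prob(\mathcal G_n(u))\lessapprox r\,\|u\|^{-3},
\]
and the event is empty unless $\|u^{-1}\|\lessapprox\|u\|\lessapprox r^{-1}$.

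Here we use that $\Gamma$ is not a lattice. By \eqref{e:T} and \eqref{e:quint},
\[
 \#\{u\in\Gamma:\|u\|\,\|u^{-1}\|\le R\}\le R^{3/2+o(1)} .
\]
So each dyadic range $U\le\|u\|<2U$ contains $\lessapprox U^3$ elements with $\mathcal G_n(u)\ne\emptyset$.
Only $O(n)$ ranges occur, and hence
\[
 \sum_{u\in\Gamma}\Prob(\mathcal G_n(u))\lessapprox r .
\]

Let $\pi(g)$ be the probability that $\mathcal G_n$ holds and $y_nx_n=g$.
Each pair in $\mathcal P_n$ has probability $\lessapprox e^{-2nh}$, so
\[
 \sum_g\pi(g)^2\lessapprox e^{-2nh}\sum_{u}\Prob(\mathcal G_n(u))\lessapprox r\,e^{-2nh}.
\]
By \eqref{e:Gn} and the Cauchy--Schwarz inequality, $\pi(g)>0$ for $\gtrapprox r\,e^{2nh}=e^{n(2h-\beta)}$ elements $g\in\Gamma$.
All of them satisfy the norm bound \eqref{e:norm}. Letting $n\to\infty$ and then $\eta\to0$, we get
\[
 2h-\beta\le\delta\,(2\lambda_1-\beta).
\]
Finally let $\beta$ increase to $\chi_1=2\lambda_1+\lambda_3$.
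\end{proof}

\subsection*{Proof of the gap}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that $\Gamma$ is not a lattice and that $\delta>3$.
Choose $v\in\fa^+$ with $t_1(v)=1$ and $\psi(v)=\delta$. Note that $-t_3(v)\le2$.
For $\tau>0$ the vector $v_\tau=v+\tau\,\iota v$ lies in the interior of $\fa^+$.
Concavity, homogeneity and $\iota$-invariance of $\psi$ give
\begin{equation}\label{e:vtau}
 \psi(v_\tau)\ge(1+\tau)\delta,\qquad t_1(v_\tau)\le1+2\tau,\qquad -t_3(v_\tau)\le2+\tau .
\end{equation}
Fix $\tau>0$ so small that $(1+\tau)\delta>3(1+2\tau)$.
For small $\epsilon$, the step distribution that Proposition~\ref{P:walks} attaches to $v_\tau$ has $h>3\lambda_1$.
Apply Proposition~\ref{P:count} to it, divide by $R$, and let $\epsilon\to0$. We obtain
\[
 2(1+\tau)\delta\le2(1+2\tau)+(\delta-1)(2+\tau)=2\delta+\tau(\delta+3).
\]
This says that $\delta\le3$, a contradiction.
\end{proof}

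\section{An application to Poisson boundaries}

By Ledrappier's theorem, the limit flag carries all the asymptotic information about a random walk on $\Gamma$.
The gap shows that the limit point alone already does so, unless $\Gamma$ is a lattice.

\begin{theorem}\label{T:poisson}
For a Zariski dense discrete subgroup $\Gamma<\SL_3(\bbR)$ the following are equivalent.
\begin{itemize}
 \item[{\rm(i)}] $\Gamma$ is not a lattice.
 \item[{\rm(ii)}] Every step distribution on $\Gamma$ satisfies $h\le3\lambda_1$.
 \item[{\rm(iii)}] For every step distribution on $\Gamma$, the space $(\bbP,\sigma)$ is the Poisson boundary.
\end{itemize}
When these conditions hold, the limit point and the limit line of every such walk are measurable functions of each other.
\end{theorem}

\begin{proof}
By \eqref{e:typical}, the walk at time $n$ takes at least $e^{nh-o(n)}$ values of norm at most $e^{n\lambda_1+o(n)}$.
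So $h\le\delta\lambda_1$, and (i) implies (ii) by Theorem~\ref{T:main}.

Assume (ii). If some step distribution had $h_F<h$, Theorem~\ref{T:dim} would give $h>h_F=3\lambda_1$.
So $h_F=h$ always, which is (iii).

If $\Gamma$ is a lattice, then $\delta=6$.
By \eqref{e:vtau} and Proposition~\ref{P:walks}, some step distribution has $h>3\lambda_1\ge h_F$, so (iii) fails.

Finally, (iii) says that the limit line is a function of the limit point.
The reverse dependence follows by applying the automorphism $g\mapsto(g^{\mathsf T})^{-1}$.
\end{proof}

\end{document}
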